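\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\B{\mathbf{B}}
\def\QQ{{\mathbb Q}}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cK{{\mathcal K}}
\def\cC{{\mathcal C}}
\def\cI{{\mathcal I}}
\def\fm{{\mathfrak m}}
\def\fb{{\mathfrak b}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Uniruledness of base loci in positive characteristic]{Uniruledness of base loci of adjoint divisors in positive characteristic}
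\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in every dimension and every positive characteristic the theorem of Takayama stating that the stable, augmented and restricted base loci of the canonical divisor of a smooth projective variety of general type have uniruled components. More generally, if $A$ is ample and $Z$ is a component of one of the base loci of $K_X+\Delta+A$, we show that $Z$ is covered by rational curves of $A$-degree at most $2\dim Z$, provided that $(X,\Delta)$ is $F$-pure at the generic point of $Z$. Neither resolution of singularities nor the minimal model program is used.
\end{abstract}

\maketitle

\section{Introduction}
The ground field $k$ is algebraically closed of characteristic $p>0$. Let $D$ be a $\QQ$-Cartier $\QQ$-divisor on a normal projective variety $X$, and let $\B(D)$ be its stable base locus. Perturbing $D$ by an ample divisor $H$ gives the \emph{augmented} and \emph{restricted base loci} of \cite{elmnp1},
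$$
\B_+(D):=\bigcap_{\eps\in\QQ_{>0}}\B(D-\eps H),\qquad
\B_-(D):=\bigcup_{\eps\in\QQ_{>0}}\B(D+\eps H).
$$
They are empty exactly when $D$ is ample, respectively nef. By a component of $\B_-(D)$ we mean a subvariety which is maximal among those contained in some $\B(D+\eps H)$.

Mori theory predicts that rational curves account for any failure of positivity of the canonical divisor. Over the complex numbers, Takayama \cite{t} made this precise by showing that the components of the three base loci of $K_X$ are uniruled when $X$ is smooth of general type. He also treated big divisors on varieties with trivial canonical class. Boucksom, Broustet and Pacienza \cite{bbp} extended his results to klt pairs in characteristic zero.

The purpose of this paper is to prove such statements in characteristic $p$. A \emph{pair} $(X,\Delta)$ consists of a normal projective variety and an effective Weil $\QQ$-divisor such that $K_X+\Delta$ is $\QQ$-Cartier. The notions of $F$-purity and strong $F$-regularity are recalled in \S\ref{sec:frob}. Both hold at every point when $X$ is smooth and $\Delta=0$.

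\begin{thmA}
Let $(X,\Delta)$ be a pair, let $A$ be an ample $\QQ$-divisor, and set $D:=K_X+\Delta+A$. Let $Z$ be an irreducible component of $\B(D)$, $\B_+(D)$ or $\B_-(D)$, and assume that $(X,\Delta)$ is $F$-pure at the generic point of $Z$. Then $Z$ is covered by rational curves $\Gamma$ such that
$$
A\cdot\Gamma\le 2\dim Z.
$$
In particular, $Z$ is uniruled.
\end{thmA}

Here a collection of curves \emph{covers} $Z$ if its union is dense in $Z$. Rational curves of bounded degree form finitely many families, which explains the last assertion. No separability is claimed. Note that the singularities of the pair are arbitrary away from the generic point of $Z$.

For strongly $F$-regular pairs the ample summand can be dispensed with, and the rational curves can be found in the fibres of the Kodaira maps $\Phi_m:X\dashrightarrow\PP H^0(X,mL)$.

\begin{thmB}
Let $(X,\Delta)$ be a pair and let $L$ be a $\QQ$-Cartier $\QQ$-divisor such that $aL-(K_X+\Delta)$ is nef for some rational number $a\ge0$. Let $Z\subseteq X$ be a subvariety at whose generic point $(X,\Delta)$ is strongly $F$-regular.
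\begin{itemize}
\item[(i)] If $L$ is big and $Z$ is a component of $\B(L)$ or $\B_+(L)$, then $Z$ is uniruled.
\item[(ii)] If $L$ is pseudoeffective and $Z$ is a component of $\B_-(L)$, then $Z$ is uniruled.
\item[(iii)] If $L$ is big, $mL$ is Cartier, and $Z$ is a component of $\B_+(L)$ not contained in $\Bs(mL)$, then $Z$ is covered by rational curves contracted by $\Phi_m$.
\end{itemize}
\end{thmB}

Taking $X$ smooth and $\Delta=0$, with either $L=K_X$ or $-K_X$ nef, we get Takayama's uniruledness theorems in every dimension and every positive characteristic. For instance, a smooth projective variety with big canonical divisor and no rational curves is canonically polarized.

The proof in \cite{t} rests on log resolutions and on an extension theorem for pluricanonical forms, and that of \cite{bbp} on the minimal model program \cite{bchm,k}. In characteristic $p$, the second approach is limited to the range where that program is known, such as threefolds with $p>5$ \cite{hx,bw}. For fourfold pairs, the recent cone theorem of Waldron \cite{w} assumes the existence of log resolutions. In arbitrary dimension, the results we know of produce rational curves covering the ambient variety. A smooth variety with $\B_-(K_X)=X$ is uniruled by \cite{mm,bdpp} (see \cite{fl,das}), and globally $F$-regular varieties are rationally chain connected by a recent theorem of Jovinelly, Lehmann and Riedl \cite{jlr}. To our knowledge, Theorem B was open from dimension four on, even for $L=K_X$ on a smooth variety. We do not treat pairs that are klt but not $F$-pure at the generic point of $Z$.

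Our plan follows that of Takayama: we make $Z$ a centre of a suitable boundary, produce sections that do not vanish on $Z$, and conclude by Diophantine approximation at a threshold. The main obstacle is that $Z$ may be very singular even if $X$ is smooth. In \S\ref{sec:mm} we show that, for the purpose of finding rational curves, the Mather canonical classes of the birational models of $Z$ can replace the canonical class of a resolution. In \S\ref{sec:frob} we show that Frobenius adds these same classes to linear series restricted from $X$ to $Z$. The last ingredient is the theorem of Boucksom, Cacciola and Lopez \cite{bcl} that the restricted volume vanishes on each component of an augmented base locus.

\section{A Miyaoka--Mori-type criterion for singular varieties}\label{sec:mm}
Varieties are integral. Apart from $K_X$, $\Delta$ and the divisors formed from them, all $\QQ$-divisors are $\QQ$-Cartier. A \emph{model} of a projective variety is a normal projective variety with a birational morphism onto it. Divisors on different models are added and compared after pulling back to a common model.

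In this section $Y$ is a normal projective variety of dimension $d\ge1$, with function field $K$, and $\omega_K:=\Omega^d_{K/k}$. For $z=(z_1,\dots,z_d)\in K^d$ we write $dz:=dz_1\wedge\dots\wedge dz_d$, and we call $z$ a \emph{frame} if $dz\neq0$. A \emph{Mather bundle} on a model $Y'$ is an invertible subsheaf $\cK$ of the constant sheaf $\omega_K$ which is generated, near each point $y\in Y'$, by a form $dz$ with $z\in\cO_{Y',y}^d$. For example, if $Y_1$ is any model, the image of $\Omega^d_{Y_1}$ in $\omega_K$ generates a Mather bundle on the normalized Nash blow-up of $Y_1$. This is the Mather canonical class of \cite{dfei}.

\begin{prop}\label{prop:mm}
Let $P$ be an ample $\QQ$-divisor on $Y$. If $Y$ is not covered by rational curves $\Gamma$ with $P\cdot\Gamma\le2d$, then there is a Mather bundle $\cK$ on some model of $Y$ such that $\cK+P$ is big.
\end{prop}

When $Y$ has a resolution, this follows from \cite{mm,bdpp}. In general we have to deform curves that pass through singular points, and we do so by means of Taylor expansions.

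We first fix some notation. A frame $z$ is a $p$-basis of $K$. Thus, for $q=p^e$, each $g\in K$ has a unique expansion
\begin{equation}\label{eq:comp}
g=\sum_{\alpha\in\{0,\dots,q-1\}^d}g_\alpha^q\,z^\alpha .
\end{equation}
We call the $g_\alpha$ the \emph{$z$-components} of $g$ of level $e$. Components of level $e+1$ are components of level $1$ of components of level $e$. The Cartier operator $\cC:\omega_K\to\omega_K$ satisfies $\cC(g^p\theta)=g\,\cC(\theta)$ and
\begin{equation}\label{eq:cartier}
g_\alpha\,dz=\cC^e\big(g\,z^{q-1-\alpha}\,dz\big),
\end{equation}
where $q-1-\alpha$ has entries $q-1-\alpha_i$. It preserves regular forms on smooth varieties, hence the canonical module $\omega_R\subset\omega_K$ of every normal finitely generated $k$-algebra $R$ with fraction field $K$. Therefore
\begin{equation}\label{eq:finite}
g\in R,\ z\in R^d\quad\Longrightarrow\quad g_\alpha\,dz\in\omega_R\ \text{ for all components of all levels.}
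\end{equation}
The Hasse derivatives $\partial^{[\beta]}$, $\beta\in\NN^d$, are the coefficients of the Taylor homomorphism $K\to K[[u_1,\dots,u_d]]$, $g\mapsto\sum_\beta\partial^{[\beta]}g\,u^\beta$, which sends $z_i$ to $z_i+u_i$. If $|\beta|<q$, then $\partial^{[\beta]}$ is $K^q$-linear, and so
\begin{equation}\label{eq:hasse}
\partial^{[\beta]}g=\sum_{\alpha\ge\beta}\binom{\alpha}{\beta}g_\alpha^q\,z^{\alpha-\beta}.
\end{equation}
Finally, let $\cI\subseteq\cO_Y$ be the annihilator of the cokernel of $\Omega^d_Y\to\omega_Y$. This ideal is trivial on the smooth locus.

The proof of Proposition \ref{prop:mm} uses three lemmas. The first one takes the place of local uniformization.

\begin{lemma}\label{lem:val}
Let $\Spec R_0\subseteq Y$ be an affine open subset, let $V\supseteq R_0$ be a valuation ring of $K$, and let $n\ge1$. There exist a finitely generated $k$-algebra $R$ with $R_0\subseteq R\subseteq V$, frames $z,w\in R^d$ and non-zero elements $b,h\in R$ such that $\cI R=hR$ and
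\begin{itemize}
\item[(a)] $b\,g_\alpha\in R$ for all $z$-components $g_\alpha$, of any level, of all $g\in R_0$;
\item[(b)] $h\,\big(b^{-pd}\,dz/dw\big)^n\in R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v$ be the valuation of $V$. Inequalities are taken in its value group tensored with $\QQ$. Choose $h\in\cI(\Spec R_0)$ generating $\cI V$.

Given a frame $z\in V^d$, let $R_1\subseteq V$ be the normalization of $R_0[z]$. By (\ref{eq:finite}), the $R_1$-module spanned by all $z$-components of elements of $R_0$ is generated by finitely many of these components. It is therefore enough to find frames $z,w\in V^d$ and $0\ne b\in V$ such that
\begin{equation}\label{eq:goal}
v(g_\alpha)\ge-v(b)\ \text{ for all these components},\qquad v(dw/dz)+pd\,v(b)\le v(h)/n.
\end{equation}
Indeed, $R$ is then obtained by adjoining finitely many elements of $V$ to $R_1$.

Choose $z^0\in R_0^d$ such that the image of $\Omega^d_{R_0}$ in $\omega_K$ is contained in $V\,dz^0$. By (\ref{eq:finite}) and the definition of $\cI$, the first condition in (\ref{eq:goal}) holds for $z=z^0$ and $b=h$. If some frame $w\in V^d$ satisfies $v(dw/dz^0)\le-pd\,v(h)$, we are done. We may thus assume that
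\begin{equation}\label{eq:bounded}
v(dw/dz^0)>-pd\,v(h)\quad\text{for all }w\in V^d.
\end{equation}
Taking $w=z^0$ shows that $v(h)>0$. Set $\delta:=v(h)/(4p^2d^2n)$. There is a frame $z\in V^d$ such that $v(dw/dz)>-\delta$ for all $w\in V^d$. Otherwise, starting from $z^0$, we could lower the value by at least $\delta$ any number of times, contradicting (\ref{eq:bounded}). Replacing one entry of $z$ by an element $g\in V$, we get
\begin{equation}\label{eq:der}
v(\partial_ig)>-\delta\quad\text{for all }g\in V,\qquad\text{where }\partial_i:=\partial/\partial z_i.
\end{equation}

We claim that there are a valuation ring $W\supseteq V$ of $K$ and an element $\pi\in V$ with
$$
v>-\delta\text{ on }W,\qquad v(\pi)\le2\delta,\qquad \pi\,\partial_iW\subseteq W\text{ for all }i.
$$
If some $\pi\in K$ has value in $[\delta,2\delta]$, take $W=V$. If not, no element has value in $[-2\delta,-\delta]$ either, so $W:=\{v>-\delta\}$ is a ring. It contains $V$, hence is a valuation ring. Each element of $W\setminus V$ has the form $1/g$ with $g\in V$, and $\partial_i(1/g)=-(1/g)^2\partial_ig$ lies in $W$ by (\ref{eq:der}). We can then take $\pi=1$, and the claim is proved.

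The components of level $1$ of $g\in K$ are given by
$$
g_\alpha^p=(-1)^d\,\partial_1^{p-1}\cdots\partial_d^{p-1}\big(g\,z^{p-1-\alpha}\big).
$$
The operators $\pi^p\partial_i$ preserve $W$, and multiplication by $\pi^p$ commutes with each $\partial_i$. Setting $\rho:=\pi^{d(p-1)}$, we deduce that $(\rho g_\alpha)^p\in W$, and hence $g_\alpha\in\rho^{-1}W$, for all $g\in W$. It follows that the components of level $1$ of an element of $\rho^{-2}W\subseteq\rho^{-p}W$ lie again in $\rho^{-2}W$. By induction on the level, all components of elements of $R_0$ lie in $\rho^{-2}W$. Their values are thus at least $-4d(p-1)\delta-\delta\ge-4pd\delta$.

By the finiteness noted above, one of these components has minimal value. Let $b$ be its inverse. Since $1$ is a component, $0\le v(b)\le4pd\delta$, and (\ref{eq:goal}) holds with $w=z$.
\end{proof}

\begin{rem}
The frame $z$ almost realizes the K\"ahler seminorm studied by Temkin \cite{te}, and the bound on its components is related to Gabber's Cartier isomorphism for valuation rings (see \cite{kst}). Using Frobenius to control a radius of convergence is a familiar idea of Dwork. None of these results is needed here.
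\end{rem}

Now let $C$ be a smooth projective curve of genus $g_C$, and let $f:C\to Y$ be a morphism sending the generic point to a smooth point $\xi$ of $Y$. Let $c\in C$ be a closed point, with uniformizer $t_c$. Consider \'etale coordinates $z\in\cO_{Y,\xi}^d$ at $\xi$, so that the Hasse derivatives preserve $\cO_{Y,\xi}$, and an integer $a\ge0$. We say that $(z,a)$ is \emph{admissible at $c$} if $f(c)$ has an affine neighbourhood $\Spec R_0$ such that
$$
\ord_cf^*\big(\partial^{[\beta]}g\big)\ge-a|\beta|\qquad\text{for all }g\in R_0\text{ and }\beta\in\NN^d .
$$

\begin{lemma}\label{lem:def}
Suppose given an admissible $(z_c,a_c)$ at each closed point $c\in C$. Assume that, for all $c$ in a dense open subset $C^\circ$, we have $a_c=0$ and $z_c$ is a system of \'etale coordinates at the smooth point $f(c)$. Let $E\subset f^*T_Y\otimes k(C)$ be the vector bundle whose stalk at $c$ has the basis $t_c^{a_c}\,\partial/\partial z_{c,i}$, $1\le i\le d$. Then, for every finite subset $\Sigma\subset C^\circ$,
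$$
\dim_{[f]}\Mor(C,Y;f|_\Sigma)\ge\deg E+d\,(1-g_C-|\Sigma|).
$$
\end{lemma}

\begin{proof}
Replace $a_c$ by $1$ for $c\in\Sigma$. This replaces $E$ by $E':=E(-\Sigma)$, and the right-hand side above is $\chi(C,E')$.

Let $(\Lambda,\fm_\Lambda)$ be a local Artin $k$-algebra with residue field $k$. Since $z_c$ is \'etale at $\xi$, the homomorphisms $\cO_{Y,\xi}\to\Lambda\otimes k(C)$ lifting $f^*$ correspond bijectively to the tuples $u\in(\fm_\Lambda\otimes k(C))^d$, through the formula
\begin{equation}\label{eq:taylor}
g\longmapsto\sum_\beta f^*\big(\partial^{[\beta]}g\big)\,u^\beta .
\end{equation}
Call a deformation of $f$ over $\Lambda$, defined on an open subset of $C$, \emph{allowed} if at each point $c$ of this subset the corresponding tuple $u$ lies in $(\fm_\Lambda\otimes t_c^{a_c}\cO_{C,c})^d$. The condition is automatic on $C^\circ\setminus\Sigma$. At $c\in\Sigma$ it says that the image of $c$ does not move. At each of the finitely many other points it is the vanishing of an element of $\Lambda\otimes_k(k(C)/t_c^{a_c}\cO_{C,c})^d$ which depends functorially on $\Lambda$, so it is a closed condition. Allowed deformations of $f$ on all of $C$ are therefore pro-represented by a quotient $T$ of the complete local ring of $\Mor(C,Y;f|_\Sigma)$ at $[f]$.

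By admissibility, for \emph{every} $u\in(\fm_\Lambda\otimes t_c^{a_c}\cO_{C,c})^d$ the map (\ref{eq:taylor}) sends $R_0$ into $\Lambda\otimes\cO_{C,c}$. Germs at $c$ of allowed deformations thus correspond bijectively to such tuples. Let $\Lambda'\to\Lambda$ be a surjection whose kernel $J$ satisfies $\fm_{\Lambda'}J=0$. It follows that an allowed deformation over $\Lambda$ has allowed liftings to $\Lambda'$ locally on $C$. By (\ref{eq:taylor}), changing $u$ by $u'\in(J\otimes t_c^{a_c}\cO_{C,c})^d$ changes the lifting by the derivation $\sum_iu'_i\,\partial/\partial z_{c,i}$. Hence the allowed liftings form a torsor under $J\otimes E'$.

The classes of these torsors give an obstruction theory for $T$, with tangent space $H^0(C,E')$ and obstruction space $H^1(C,E')$. As in \cite{mo} (see \cite[\S6.2]{fg} for the general statement), $T$ is then a quotient of a power series ring in $h^0(E')$ variables by at most $h^1(E')$ equations. Thus $\dim T\ge\chi(C,E')$.
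\end{proof}

\begin{lemma}\label{lem:dim}
For each $n\ge1$ there exist a model $\mu:Y'\to Y$, a Mather bundle $\cK$ on $Y'$ and a smooth dense open subset $U\subseteq Y$ over which $\mu$ is an isomorphism, with the following property. If $f':C\to Y'$ is a morphism from a smooth projective curve such that the image of $f:=\mu\circ f'$ meets $U$, and $\Sigma\subset f^{-1}(U)$ is finite, then
$$
\dim_{[f]}\Mor(C,Y;f|_\Sigma)\ge-\deg f'^*\cK-\frac1n\sum_{c\in C}\ord_c(\cI\cO_C)+d\,(1-g_C-|\Sigma|).
$$
\end{lemma}

\begin{proof}
The Riemann--Zariski space of $K/k$ is quasi-compact. Lemma \ref{lem:val} thus provides finitely many data $(R_{0,j}\subseteq R_j,z_j,w_j,b_j,h_j)$ such that every valuation ring of $K/k$ contains some $R_j$. Let $Y_1$ be a model of $Y$ dominating a projective closure of each $\Spec R_j$. Every point of $Y_1$ is the centre of a valuation, so the preimages of the $\Spec R_j$ cover $Y_1$. Let $Y'$ be the normalized Nash blow-up of $Y_1$, let $\cK$ be the Mather bundle generated by $\Omega^d_{Y_1}$, and let $U_j\subseteq Y'$ be the preimage of $\Spec R_j$. Then $dw_j$ is a section of $\cK$ on $U_j$.

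Fix $0\ne\theta\in\omega_K$. Choose a smooth open subset $U$ over which $\mu$ is an isomorphism, on which all elements of the $R_j$ are regular, all $b_j$ and $h_j$ are units, and each of the forms $\theta$, $dz_j$, $dw_j$ generates $\omega_Y$.

Given $f'$ and $c\in C$, pick $j$ with $f'(c)\in U_j$, so that $f^*R_j\subseteq\cO_{C,c}$. Set $z_c:=z_j$ and $a_c:=p\ord_c b_j$, where we omit $f^*$ from the notation. For $\beta\ne0$ there is a power $q$ of $p$ with $|\beta|<q\le p|\beta|$. By (\ref{eq:hasse}) and (a),
$$
\partial^{[\beta]}R_{0,j}\subseteq b_j^{-q}R_j\subseteq b_j^{-p|\beta|}R_j .
$$
Hence $(z_c,a_c)$ is admissible, and Lemma \ref{lem:def} applies with $C^\circ=f^{-1}(U)$. The rational section $\theta^{-1}$ of $\det E$ has order $\ord_c(dz_j/\theta)-d\,a_c$ at $c$. By (b), this is at least
$$
\ord_c(dw_j/\theta)-\tfrac1n\ord_ch_j\ \ge\ \ord_c(\theta_c/\theta)-\tfrac1n\ord_c(\cI\cO_C),
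$$
where $\theta_c$ generates $\cK$ at $f'(c)$. Since $\sum_c\ord_c(\theta_c/\theta)=-\deg f'^*\cK$, summing over $c$ gives the required bound on $\deg E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mm}]
We use two known facts, both valid on singular projective varieties.
\begin{itemize}
\item A divisor that is not pseudoeffective has negative degree on the image of a complete intersection curve of very ample divisors on some model. This is due to \cite{bdpp}; see \cite[\S5]{das} for arbitrary characteristic. Such a curve can be chosen irreducible and meeting any given dense open subset.
\item If $f:C\to Y$ is non-constant, $\Sigma\ne\emptyset$ and $\dim_{[f]}\Mor(C,Y;f|_\Sigma)\ge1$, then some rational curve $\Gamma$ meeting $f(\Sigma)$ satisfies $P\cdot\Gamma\le2\deg f^*P/|\Sigma|$. This is due to \cite{mm}; see \cite[Prop.~3.5]{de}.
\end{itemize}

Assume that $\cK+P$ is never big. Choose $m\ge1$ such that $mP$ is Cartier and $\cI(mP)$ is globally generated. Choose a rational $\eps\in(0,\frac12)$ with $2d/(1-2\eps)<2d+1/m$, and apply Lemma \ref{lem:dim} with $n\ge m/\eps$. The open set $U$ may be shrunk at will, so it suffices to find a rational curve of degree at most $2d$ that meets $U$.

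Since $P$ is big on $Y'$, the class $\cK+(1-\eps)P$ is not pseudoeffective. There is therefore a non-constant $f':C\to Y'$ whose image meets $U$ and such that $-\deg f'^*\cK>(1-\eps)\lambda$, where $\lambda:=\deg f^*P>0$. We also have $\sum_c\ord_c(\cI\cO_C)\le m\lambda$.

Compose $f'$ with a $k$-linear Frobenius morphism of large degree $q$. The genus of the source is unchanged, and all these degrees are multiplied by $q$. Choose a set $\Sigma$ of $\lfloor q(1-2\eps)\lambda/d\rfloor-g_C$ points mapping into $U$. By Lemma \ref{lem:dim}, the space of morphisms fixing $\Sigma$ has dimension at least $d$ at the composed map. We obtain a rational curve $\Gamma$ meeting $U$ with $P\cdot\Gamma\le2q\lambda/|\Sigma|$. For large $q$ this is less than $2d+1/m$. As $P\cdot\Gamma\in\frac1m\ZZ$, we get $P\cdot\Gamma\le2d$.
\end{proof}

\section{A Frobenius estimate for restricted linear series}\label{sec:frob}
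In this section $X$ is a normal projective variety and $Z\subseteq X$ is a subvariety of dimension $d\ge1$. We denote by $\eta$ its generic point, by $\fm\subset\cO_{X,\eta}$ the maximal ideal, and by $K$ its function field. We fix a very ample divisor $H$ on $X$.

For a Cartier divisor $L$ on $X$, let $H^0(X|Z,L)$ be the image of $H^0(X,L)$ in $H^0(Z,L|_Z)$. If it is non-zero, we denote by $\Mov(L)$ the moving part of this linear series on a model of $Z$ where its base ideal is invertible. Given a $\QQ$-divisor $L$ on $X$ and a $\QQ$-divisor $P$ on a model of $Z$, we write
$$
L\succeq P
$$
if there is $m\ge1$ such that $mL$ is Cartier, $H^0(X|Z,mL)\ne0$, and $\Mov(mL)-mP$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor.

Multiplying sections shows that $m$ may be replaced by any multiple, and that the relation is stable under sums and positive rational multiples. It only depends on the $\QQ$-linear equivalence classes, and it persists when an effective divisor is subtracted from $P$. We have $L\succeq0$ if and only if $Z\not\subseteq\B(L)$, and $L\succeq L|_Z$ when $L$ is ample.

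Let $G$ be a Cartier divisor on $X$ and $q=p^e$ with $e\ge1$. We say that an $\cO_X$-linear map
$$
\varphi:F^e_*\cO_X(-G)\to\cO_X
$$
is \emph{centred at $Z$} if, after trivializing $G$ at $\eta$, we have $\varphi(\fm)\subseteq\fm$ and $\varphi(\cO_{X,\eta})\not\subseteq\fm$. The \emph{class} of $\varphi$ is the $\QQ$-divisor $M:=G/(q-1)$. This is the setting of Schwede's $F$-adjunction \cite{sc}.

The next result says that adding $M$ to a divisor adds a Mather bundle to its restricted linear series. The fixed divisor $S$ plays the role of the ample twist in Siu's proof of the invariance of plurigenera \cite{si}.

\begin{prop}\label{prop:step}
Let $\cK$ be a Mather bundle on a model $Y$ of $Z$. There is an ample divisor $S$ on $Y$ with the following property. Let $M$ be the class of a map centred at $Z$, let $L$ be a Cartier divisor on $X$, let $Q$ be a semiample $\QQ$-divisor on $Y$, and let $\eps\in\QQ_{>0}$. Then
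$$
L-M-\eps H\succeq S+Q\quad\Longrightarrow\quad L\succeq S+Q+\cK .
$$
\end{prop}

\begin{proof}
Cover $Y$ by finitely many open sets, on each of which $\cK$ is generated by $dz$ for a regular frame $z$. The ideal sheaf of those $a\in\cO_Y$ such that $az^I\in\cO_Y$ for all $I\in\{0,1\}^d$ is trivial on the corresponding open set. Take $S$ ample such that all these ideals become globally generated after twisting by $S$. Then for each $y\in Y$ there are $z\in\cO^d_{Y,y}$ and $a\in K$ such that $dz$ generates $\cK_y$, $a$ generates $\cO_Y(S)_y$, and
\begin{equation}\label{eq:S}
az^I\in H^0(Y,S)\quad\text{for all }I\in\{0,1\}^d.
\end{equation}

Let $\varphi:F^e_*\cO_X(-G)\to\cO_X$ be the given map. We choose $L$, $G$, $H$ in their linear equivalence classes so that their supports do not contain $Z$ and $H$ is effective. For an integral combination $T$ of these three divisors, we view sections as rational functions and identify $H^0(X|Z,T)$ with a subspace $W(T)\subset K$. Then $\Mov(T)$ is an actual divisor, with
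$$
v(\Mov(T))=-\min\{v(g)\mid g\in W(T)\}
$$
for every divisorial valuation $v$ of $K$.

Set $L':=L-M-\eps H$. After changing $Q$ in its $\QQ$-linear equivalence class, we may choose $r\ge1$ so divisible that $r/(q-1)$ and $r\eps$ are integers, $r\eps\ge2$, $rQ$ is base point free, and $\Mov(rL')\ge r(S+Q)$. There is $i\in\{0,\dots,r-1\}$ such that $r$ divides $q^n+i$ for infinitely many $n$. We only consider such $n$, and we put $j:=(q^n+i)/r$.

We claim that there is $c\in K^*$, independent of $n$, such that for large $n$
\begin{equation}\label{eq:cond}
c\cdot H^0\big(Y,jr(S+Q)\big)\subseteq W\big(q^nL-(q^n-1)M\big).
\end{equation}
Let $W$ be the span of $W(rL')\cdot W(H)$. On a suitable model, $W$ generates the divisor $P:=\Mov(rL')+H|_Z\ge r(S+Q)$ and defines a birational morphism onto its image. The ring $\bigoplus_{l\ge0} H^0(lP)$ is thus finite over its subring $\bigoplus_{l\ge0}W^l$, with the same fraction field. The conductor contains a non-zero homogeneous element $c_1$, say of degree $j_0$, and so
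$$
c_1\cdot H^0\big(Y,jr(S+Q)\big)\subseteq W^{j+j_0}\subseteq W\big((j+j_0)(rL'+H)\big).
$$
On the other hand,
$$
q^nL-(q^n-1)M-(j+j_0)(rL'+H)=T+j(r\eps-1)H,
$$
where $T:=M-(i+j_0r)L'-(i\eps+j_0)H$ does not depend on $n$. This identity shows that $T$ is an integral combination of $L$, $G$, $H$. The spaces $W(T+lH)$ increase with $l$ and are eventually non-zero, so they contain a fixed $c_2\ne0$ for large $l$. Then $c:=c_1c_2$ satisfies (\ref{eq:cond}).

The map $\varphi$ sends $H^0(X,qT'-G)$ to $H^0(X,T')$ for each Cartier divisor $T'$. As it is centred at $Z$, it induces a non-zero $K$-linear map $\bar\varphi:F^e_*K\to K$, and by iteration
\begin{equation}\label{eq:iter}
\bar\varphi^{\,n}\Big(W\big(q^nL-(q^n-1)M\big)\Big)\subseteq W(L).
\end{equation}
Fix $0\ne\theta\in\omega_K$. Since $\operatorname{Hom}_K(F^e_*K,K)$ has dimension one over $F^e_*K$, there is $s\in K^*$ with $\bar\varphi(x)\theta=\cC^e(xs\theta)$ for all $x\in K$. Consequently
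$$
\bar\varphi^{\,n}(x)\,\theta=\cC^{ne}\big(x\,s^{(q^n-1)/(q-1)}\,\theta\big).
$$

Now let $v$ be a divisorial valuation of $K$. Choose $a$ and $z$ as in (\ref{eq:S}) at its centre on $Y$, and $g\in H^0(Y,rQ)$ with $v(g)=-r\,v(Q)$. For $\alpha\in\{0,\dots,q^n-1\}^d$, the function
$$
x_\alpha:=g^j\,a^{q^n+i}\,z^{q^n-1-\alpha}
$$
lies in $H^0(Y,jr(S+Q))$, because it is $g^j$ times a product of $jr$ functions $az^I$. Set
$$
f_n:=c\,g^j\,a^i\,s^{(q^n-1)/(q-1)}\,\theta/dz\in K^*,
$$
and let $(f_n)_\alpha$ be its $z$-components of level $ne$. By (\ref{eq:cartier}), (\ref{eq:cond}) and (\ref{eq:iter}),
$$
a\,(f_n)_\alpha\,dz/\theta=\bar\varphi^{\,n}(c\,x_\alpha)\in W(L).
$$
In particular $W(L)\ne0$. Since the entries of $z$ have non-negative value, (\ref{eq:comp}) shows that $v((f_n)_\alpha)\le v(f_n)/q^n$ for some $\alpha$. As $n\to\infty$, the quotient $v(f_n)/q^n$ tends to $-v(Q)+v(s)/(q-1)$. Hence
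$$
v(\Mov(L))\ge v(S)+v(Q)+v(\theta/dz)-\frac{v(s)}{q-1}.
$$
Here $v(\theta/dz)$ is the value of $v$ on the divisor $K_\theta$ of $\theta$, viewed as a rational section of $\cK$. Since $v$ is arbitrary, $\Mov(L)\ge S+Q+K_\theta-\frac1{q-1}\dv(s)$, as required.
\end{proof}

It remains to construct maps centred at $Z$. Following \cite{hw}, a pair $(X,\Delta)$ is \emph{$F$-pure} at $\eta$ if the natural map
$$
\cO_X\to F^e_*\cO_X\big(\lfloor(p^e-1)\Delta\rfloor\big)
$$
splits at $\eta$; we only require this for infinitely many $e$. The pair is \emph{strongly $F$-regular} at $\eta$ if, for every effective Cartier divisor $E$, the map $\cO_X\to F^e_*\cO_X(\lceil(p^e-1)\Delta\rceil+E)$ splits at $\eta$ for some $e\ge1$. The next lemma is a variant of the usual construction of an $F$-pure centre from a base ideal (compare \cite{ctx}).

\begin{lemma}\label{lem:centre}
Let $(X,\Delta)$ be $F$-pure at $\eta$, and assume that $Z$ is a component of $\B(D)$ for some $\QQ$-divisor $D$. For every $\eps\in\QQ_{>0}$ there are a map centred at $Z$, of class $M$, and a rational number $c\ge0$, such that $K_X+\Delta+cD+\eps H-M$ is ample.
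\end{lemma}

\begin{proof}
Choose $r\ge1$ such that $r\Delta$ is integral and $r(K_X+\Delta)$ is Cartier. Let $H_1$ be an ample divisor such that the sheaves $\cI_Z(H_1)$ and $\cO_X(H_1-iK_X-\lfloor i\Delta\rfloor)$, for $0\le i<r$, are globally generated. Take $q=p^e$ for which the splitting exists, write $q-1=ur+i$ with $0\le i<r$, and set $G_0:=ur(K_X+\Delta)+H_1$. Duality for Frobenius gives
$$
\mathcal{H}om\big(F^e_*\cO_X(\lfloor(q-1)\Delta\rfloor-G_0),\cO_X\big)\simeq F^e_*\cO_X\big(H_1-iK_X-\lfloor i\Delta\rfloor\big).
$$
This sheaf is generated over $F^e_*\cO_X$ by its global sections. By $F$-purity, one of these sections restricts to a map $\psi:F^e_*\cO_X(-G_0)\to\cO_X$ with $\psi(\cO_{X,\eta})\not\subseteq\fm$. Here and below, line bundles are trivialized at $\eta$.

Pick $m$ such that $mD$ is Cartier and $\Bs(mD)=\B(D)$. The base ideal $\fb\subseteq\cO_{X,\eta}$ of $mD$ satisfies $\fm^{l_0}\subseteq\fb\subseteq\fm$ for some $l_0\ge1$. (If $Z=X$, both ideals are zero, and $\nu=l=0$ below.) Since $\psi(\fm^{[q]})\subseteq\fm$, there is a largest $\nu\ge0$ with $\psi(\fb^\nu)\not\subseteq\fm$. Choose a product $s$ of $\nu$ sections of $mD$ such that $\psi(s\,\cO_{X,\eta})\not\subseteq\fm$. Let $l\ge0$ be the largest integer with $\psi(s\,\fm^l)\not\subseteq\fm$. Then $l<l_0$ by the maximality of $\nu$. Choose a product $s'$ of $l$ sections of $\cI_Z(H_1)$ such that $\psi(ss'\cO_{X,\eta})\not\subseteq\fm$.

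By the maximality of $l$, the map $x\mapsto\psi(ss'x)$ is centred at $Z$. It is defined on $F^e_*\cO_X(-G)$ with $G=G_0+\nu mD+lH_1$, so its class is
$$
M=K_X+\Delta+\frac{\nu m}{q-1}\,D+\frac{(l+1)H_1-i(K_X+\Delta)}{q-1}.
$$
As $l$ and $i$ are bounded, the last term tends to zero when $q\to\infty$. The lemma follows with $c=\nu m/(q-1)$.
\end{proof}

\section{Proof of the main theorems}
\subsection{Proof of Theorem A}
We keep the notation of \S\ref{sec:frob}. We need the following consequence of \cite{bcl}.

\begin{lemma}\label{lem:bcl}
If $L$ is a Cartier divisor on $X$ and $L\succeq P$ with $P$ big, then $Z$ is not an irreducible component of $\B_+(L)$.
\end{lemma}

\begin{proof}
For some $m$ the divisor $\Mov(mL)$ is big, so the map defined by $H^0(X|Z,mL)$ has an image of dimension $d$. Hence the restricted volume
$$
\vol_{X|Z}(L)=\limsup_{m\to\infty}\,d!\,m^{-d}\dim H^0(X|Z,mL)
$$
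is positive. By \cite[Thm B]{bcl}, on a normal projective variety over any algebraically closed field, the restricted volume of $L$ is zero on every irreducible component of $\B_+(L)$.
\end{proof}

Both theorems will be deduced from the next statement.

\begin{prop}\label{prop:main}
Let $(X,\Delta)$ be a pair, let $N$ be a $\QQ$-divisor, and set $D:=K_X+\Delta+N$. Let $Z$ be a component of $\B(D)$, not contained in $\B_+(N)$, at whose generic point $(X,\Delta)$ is $F$-pure. If $P$ is an ample $\QQ$-divisor on a model $Y$ of $Z$ and $N\succeq P$, then $Y$ is covered by rational curves $\Gamma$ with $P\cdot\Gamma\le2\dim Z$.
\end{prop}

\begin{proof}
By a theorem of Zariski, a stable base locus has no isolated points (see \cite[Prop.~1.1]{elmnp2} and \cite[\S3.2]{bcl}), so $\dim Z\ge1$. Suppose that the conclusion fails. By Proposition \ref{prop:mm} and the openness of the big cone, there are a Mather bundle $\cK$ on a model of $Y$ and a rational $\delta\in(0,1)$ such that $\cK+(1-\delta)P$ is big. Let $S$ be the ample divisor attached to $\cK$ by Proposition \ref{prop:step}.

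As $Z\not\subseteq\B_+(N)$, there is a rational $\eps>0$ with $\delta N-3\eps H\succeq0$. Take $M$ and $c$ as in Lemma \ref{lem:centre}, and set $\kappa:=1+c$. Then
$$
\kappa D-M-2\eps H=(1-\delta)N+(\delta N-3\eps H)+(K_X+\Delta+cD+\eps H-M)\succeq(1-\delta)P .
$$
We deduce that, for every Cartier divisor $L$ and every rational $\lambda\ge1$,
\begin{equation}\label{eq:key}
L-\kappa D+\eps H\succeq\lambda S\quad\Longrightarrow\quad L\succeq\lambda S.
\end{equation}
Indeed, adding the two relations gives $L-M-\eps H\succeq S+Q$, where $Q:=(\lambda-1)S+(1-\delta)P$ is semiample. Proposition \ref{prop:step} then yields $L\succeq\lambda S+(\cK+(1-\delta)P)$, and the term in parentheses is big.

Consider the threshold
$$
\tau:=\inf\{x\in\QQ_{\ge0}\mid D+xH\succeq0\}\in[0,+\infty),
$$
and, for rational $x>\tau$, set
$$
\rho(x):=\sup\{\lambda\in\QQ_{\ge0}\mid D+xH\succeq\lambda S\}.
$$
This number is finite, since $D+xH\succeq\lambda S$ forces $(D+xH)|_Z-\lambda S$ to be pseudoeffective. It is positive, since $D+xH\succeq(x-x_0)H|_Z$ for rational $x_0\in(\tau,x)$. The function $\rho$ is concave because $\succeq$ is additive. Therefore $\rho(x)/(x-\tau)$ is non-increasing, and it has a limit
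$$
\sigma:=\lim_{x\downarrow\tau}\frac{\rho(x)}{x-\tau}\in(0,+\infty].
$$

We apply (\ref{eq:key}) to divisors $L_n:=t_nD+x_nH$, where $t_n,x_n\in\NN$, $t_nD$ is Cartier, $t_n\to\infty$, and $x_n-t_n\tau$ converges to some $y\ge0$. Set $\gamma:=\eps+\kappa\tau>0$. For large $n$ we have
$$
L_n-\kappa D+\eps H=(t_n-\kappa)(D+x_n'H),\qquad x'_n-\tau=\frac{x_n-t_n\tau+\gamma}{t_n-\kappa}>0,
$$
and $(t_n-\kappa)\rho(x'_n)$ tends to $\sigma(y+\gamma)$. By (\ref{eq:key}), for every rational $\lambda$,
\begin{equation}\label{eq:limit}
1\le\lambda<\sigma(y+\gamma)\quad\Longrightarrow\quad L_n\succeq\lambda S\ \text{ for large }n.
\end{equation}

Assume first that $\sigma<\infty$. We can choose $x_n$ with $x_n-t_n\tau\in[1/\sigma,1+1/\sigma]$ and pass to a subsequence, so that $y\ge1/\sigma$. Take a rational $\lambda$ with $\sigma y<\lambda<\sigma(y+\gamma)$. By (\ref{eq:limit}), $t_n\rho(x_n/t_n)\ge\lambda$ for large $n$. This is absurd, because $t_n\rho(x_n/t_n)$ tends to $\sigma y$.

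Assume now that $\sigma=\infty$. We can choose the sequence so that $x_n\le t_n\tau$ and $y=0$. This is clear if $\tau$ is rational, and otherwise it follows from the density modulo $1$ of the multiples of an irrational number. By (\ref{eq:limit}), $L_n\succeq S$ for large $n$. In particular $D+(x_n/t_n)H\succeq0$, and the definition of $\tau$ forces $x_n/t_n=\tau$. As $Z\subseteq\B(D)$, we must have $\tau>0$. Then $Z\subseteq\B(D+xH)$ for all rational $x\in[0,\tau)$, and so
$$
Z\subseteq\B_+(D+\tau H)\subseteq\B(D).
$$
Thus $Z$ is a component of $\B_+(D+\tau H)=\B_+(L_n)$, which contradicts Lemma \ref{lem:bcl}.
\end{proof}

We can now prove Theorem A. If $Z$ is a component of $\B(D)$, apply Proposition \ref{prop:main} with $N=A$, with $Y$ the normalization of $Z$, and with $P$ the pull-back of $A$. If $Z$ is a component of $\B_-(D)$, then it is a component of $\B(K_X+\Delta+(1+\eps)A)$ for some $\eps>0$, and the first case applies. Finally, $\B_+(D)=\B(K_X+\Delta+(1-\eps)A)$ for all small rational $\eps>0$. A component $Z$ of this locus is thus covered by rational curves with $(1-\eps)A\cdot\Gamma\le2\dim Z$. The numbers $A\cdot\Gamma$ have bounded denominators, so this gives $A\cdot\Gamma\le2\dim Z$ when $\eps$ is small enough. \qed

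\subsection{Proof of Theorem B}
Assume that $L$ is big, and write $L=A_0+E$ with $A_0$ ample and $E$ effective. Let $E'\ge E$ be a Cartier divisor. By strong $F$-regularity there is $q=p^e$ such that $\cO_X\to F^e_*\cO_X(\Theta)$ splits at the generic point $\eta$ of $Z$, where $\Theta:=\lceil(q-1)\Delta\rceil+E'$. Composing this splitting with itself shows that
$$
\cO_X\to F^{ne}_*\cO_X\Big(\frac{q^n-1}{q-1}\,\Theta\Big)
$$
splits at $\eta$ for all $n\ge1$. Set $\delta:=1/(q-1)$ and $\Delta':=\Delta+\delta E$. As $\Theta\ge(q-1)\Delta'$, the pair $(X,\Delta')$ is $F$-pure at $\eta$. Moreover,
$$
(a+\delta)L=K_X+\Delta'+A,\qquad\text{where }A:=\delta A_0+\big(aL-K_X-\Delta\big)\text{ is ample.}
$$
Hence (i) follows from Theorem A.

In the situation of (iii), fix an integer $t>2\dim Z$. For a small rational $\eps>0$, set $N:=(1-\eps)A+tmL$. The stable base locus of
$$
K_X+\Delta'+N=(a+\delta+tm)L-\eps A
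$$
is $\B_+(L)$. Also $Z\not\subseteq\B_+(N)$, since $Z\not\subseteq\B(L)$. Let $Y$ be the normalization of the graph of $\Phi_m|_Z$. The divisor $P:=(1-\eps)A|_Z+t\Mov(mL)$ is ample on $Y$, and $N\succeq P$. By Proposition \ref{prop:main}, $Y$ is covered by rational curves with $P\cdot\Gamma<t$. As $\Mov(mL)\cdot\Gamma$ is a non-negative integer, it must be zero. The images of these curves cover $Z$ and are contracted by $\Phi_m$, which proves (iii).

In the situation of (ii), $Z$ is a component of $\B(L+\eps H)$ for some rational $\eps>0$. The divisor $L+\eps H$ is big and $a(L+\eps H)-(K_X+\Delta)$ is nef, so (i) applies. \qed

\begin{rem}
A classical example shows that the assumptions at the generic point of $Z$ are needed. Let $X$ be the blow-up of $\PP^2$ at twelve points of a smooth cubic, let $Z$ be the strict transform of the cubic, and let $\ell$ be the pull-back of a line. The divisor $L:=\ell+Z$ is nef and big with $L\cdot Z=0$, so the elliptic curve $Z$ is a component of $\B_+(L)$. Since $K_X+Z\sim0$ and $(X,Z)$ is $F$-pure, strong $F$-regularity cannot be weakened to $F$-purity in Theorem B. For rational $\eps\in(0,1)$ the divisor $A:=L-\eps Z$ is ample and $L\sim_\QQ K_X+(1+\eps)Z+A$, so $F$-purity cannot be dropped from Theorem A.
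\end{rem}

\end{document}
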